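\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\DD}{{\mathfrak D}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\ab}{{\mathrm{ab}}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\begin{document}
\title[Undecidability in abelian extensions of function fields]{Undecidability in abelian extensions of function fields of positive characteristic}
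\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a function field of characteristic $p>0$. We prove that every abelian extension of $K$, finite or infinite, interprets arithmetic in the language of rings without parameters, and so has an undecidable first-order theory. We also show that $K$ is diophantine in its maximal abelian extension. In particular, Hilbert's Tenth Problem is undecidable over the maximal abelian extension of any global function field. The proofs use systems of Artin--Schreier equations.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Hilbert's Tenth Problem for a field asks for an algorithm that decides which systems of polynomial equations have a solution in that field. The coefficients are taken from a fixed finitely generated subfield. The decision problem for the first-order theory asks the same about arbitrary sentences. Both problems have a negative answer for $\F_p(t)$ and a positive answer for its algebraic closure. This paper is about the fields in between, and more generally about infinite algebraic extensions of function fields. Here a {\em function field} over a field $F$ is a finitely generated transcendental extension of $F$.

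Much is known about function fields of positive characteristic themselves. Pheidas (\cite{Phe91}) and Videla (\cite{Vid94}) showed that Hilbert's Tenth Problem for $\F_q(t)$ is undecidable. Eisentr\"ager and Shlapentokh proved in \cite{ES09} that every function field of characteristic $p>2$ has an undecidable first-order theory in the language of rings without parameters. In \cite{ES17} they removed the restriction on $p$, and they also settled Hilbert's Tenth Problem for the function fields that do not contain $\overline{\F}_p$. Further existential results appear in recent preprints of Pasten and Vidaux (\cite{PV26}) and of Fehm (\cite{Feh26}), who treats $F(t)$ for every $F$ of positive characteristic.

Less is known about infinite extensions. Martinez-Ranero, Salcedo and Utreras proved undecidability for certain towers of radical extensions of $\F_p(t)$ (\cite{MSU24,MU24}). Shlapentokh and Springer (\cite{SS24}) studied the algebraic extensions of $\F_p(t)$ that are $q$-bounded for a prime $q\neq p$, a condition that limits the powers of $q$ in local degrees. They obtained undecidability when, for instance, the constant field is infinite. Their method uses norm equations and needs a nontrivial Brauer group. It therefore does not reach the maximal abelian extension $\F_p(t)^{\ab}$, whose Brauer group vanishes by Tsen's theorem. For abelian extensions of $\mathbb Q$, undecidability of the {\em ring of integers} was recently proved by Springer for the maximal one (\cite{Spr26}) and by Mazur, Rubin and Shlapentokh in general (\cite{MRS26}).

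We extend the first-order theorem of \cite{ES09,ES17} from a function field $K$ of positive characteristic to {\em every} abelian extension $L$ of $K$. There is no condition on $p$, on the constant field, on the number of variables, or on the ramification. We prove that one formula defines all the finite subsets of $L$ as its parameters vary, and we use it to interpret arithmetic. For the maximal abelian extension $K^{\ab}$ we also obtain an existential result: $K$ is diophantine in $K^{\ab}$. Hilbert's Tenth Problem for an arbitrary abelian extension is left open.

Several ingredients have a history. Artin--Schreier equations are central to Pheidas' work. The groups we use are intersections of scalar multiples of the image of $y\mapsto y^p-y$, as in the work of Kaplan, Scanlon and Wagner (\cite{KSW11}). They come from forms of the additive group, whose rational points over global fields were studied by Oesterl\'e (\cite{Oes84}). Abramovich and Voloch (\cite{AV96}) observed that the number of points on such curves can be finite but unbounded in a family. Adjoints of additive polynomials go back to Ore (\cite{Ore33}). The passage from definable families of finite sets to arithmetic follows ideas of J.~Robinson (\cite{Rob62}) and Rumely (\cite{Rum80}). Our main task is to control the points of these groups over all abelian extensions at once.

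Section~\ref{model} states the results and builds a model of arithmetic, assuming that certain finite additive groups are uniformly definable. Section~\ref{tame} uses a height inequality to exclude unwanted solutions in abelian extensions of degree prime to $p$. Section~\ref{wild} handles the $p$-part of the Galois group and completes the definition of the finite groups. In Section~\ref{ground} we define $K$ in $K^{\ab}$, and in Section~\ref{coeff} we remove the parameters from the model. Two algebraic lemmas are proved in the appendix.

\section{Using finite additive groups to construct a model of the nonnegative integers}\label{model}

\subsection{Statement of results}
An {\em abelian extension} is a Galois extension, possibly infinite, with abelian Galois group. Our main result is the following.

\begin{theorem}\label{main}
Let $K$ be a function field of characteristic $p>0$ and let $L$ be an abelian extension of $K$. Then $\langle\Z_{\geq0},+,\cdot\rangle$ is interpretable in $L$ without parameters, by formulas that depend only on $p$. In particular, the first-order theory of $L$ in the language of rings without parameters is undecidable.
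\end{theorem}

It rests on a definability theorem. By an {\em instance} of a formula $\phi(\bar x,\bar w)$ we mean a set $\{\bar x: L\models\phi(\bar x,\bar b)\}$, where $\bar b$ is a tuple from $L$.

\begin{theorem}\label{finite}
For each $p$ and each $l\geq1$ there is a formula in the language of rings such that, for every $L$ as in Theorem~\ref{main}, every finite subset of $L^l$ is an instance of it. Moreover, every finitely generated subfield of $L$ is definable in $L$ with parameters.
\end{theorem}

Thus a global function field is definable in each of its abelian extensions. In the maximal abelian extension there is an existential definition, for every $K$.

\begin{theorem}\label{dioph}
Let $K$ be a function field of characteristic $p>0$. There are $t\in K$ and $r\geq1$ such that for all $z\in K^{\ab}$,
\[
z\in K\iff \exists\, y_0,\dots,y_r\in K^{\ab}\ \bigwedge_{i=0}^r\ y_i^p-y_i=t^iz .
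\]
\end{theorem}

\begin{corollary}\label{h10}
If Hilbert's Tenth Problem is undecidable for $K$, then it is undecidable for $K^{\ab}$. This is the case whenever $K$ does not contain $\overline{\F}_p$, and in particular when $K$ is a global function field.
\end{corollary}

\begin{proof}
Add $t$ to the field of coefficients and use Theorem~\ref{dioph} to restrict each unknown to $K$. For the second sentence we use the main result of \cite{ES17}: if $K$ does not contain $\overline{\F}_p$, then for some finitely generated subfield of $K$, no algorithm decides whether a polynomial over that subfield has a zero in $K$.
\end{proof}

In the same way, \cite[Corollary 1.6]{Feh26} transfers to $F(t)^{\ab}$. The three theorems above do not use any earlier undecidability result for function fields.

\subsection{Idea of proof}
By adjoining all but one element of a transcendence basis to $F$, we may assume that $K/F$ has transcendence degree one.

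\begin{notation}\label{not:K}
Let $K/F$ be a function field in one variable of characteristic $p$, and let $L/K$ be abelian. Inside an algebraic closure of $L$, let $k$ be the algebraic closure of $F$, and put $K_0=kK$ and $L_0=kL$. Then $L_0/K_0$ is abelian.

Since $K_0$ is imperfect and $k$ is perfect, we can fix $t\in K$ which is not a $p$-th power in $K_0$. The extension $L_0/k(t)$ is then separable algebraic. We may replace $K$ by a finite extension inside $L$ without changing $t$ or $L_0$.

If $Q$ is a power of $p$, then $M^{(Q)}$ is the subfield of $Q$-th powers of a field $M$, and $x^{(Q)}$ is the entrywise $Q$-th power of a vector or matrix $x$. Put $\wp(y)=y^p-y$. For a finite subset $E$ of $M$ let
\[
Z(E,M)=\{z\in M: ez\in\wp(M)\text{ for all }e\in E\}.
\]
This is an additive group. We will often use that $x^Q-x\in\wp(M)$ for $x\in M$. Finally, put $m=2(p^2+p+1)$.
\end{notation}

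The next proposition is the heart of the argument. It is proved in Sections~\ref{tame} and~\ref{wild}.

\begin{proposition}\label{key}
Let $n\geq0$ and $Q=p^n$.
\begin{enumerate}
\item[(a)] Every $\F_p$-subspace $W\subseteq L^{(Q)}$ of dimension at most $n$ equals $Z(A,L)$ for some $A\subseteq L$ with $|A|\leq m+2$.
\item[(b)] There is a finite set $E\subseteq L^{(Q)}$ with $Z(E,L_0)=0$.
\end{enumerate}
\end{proposition}

The point of (a) is that the number of equations does not depend on $n$. We will use $m$ equations to bound heights in abelian extensions of degree prime to $p$, and one more to remove the unwanted solutions of bounded height. The last equation deals with $p$-extensions. When it is needed, its coefficient is chosen in $L$ with many conjugates. Because the Galois group is commutative, this single equation then has the effect of arbitrarily many.

For the rest of this section we assume Proposition~\ref{key}.

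\subsection{From finite additive groups to arbitrary finite sets}

\begin{lemma}\label{deep}
For each $l\geq1$ there is a formula $\phi_l$, depending only on $p$ and $l$, with the following property. If $S\subseteq L^l$ has at most $n$ elements and all their coordinates lie in $L^{(p^n)}$, then $S$ is an instance of $\phi_l$.
\end{lemma}

\begin{proof}
Let $W_i$ be the $\F_p$-span of the $i$-th coordinates of the elements of $S$, and let $V=W_1\times\dots\times W_l$. Since $V$ is finite and $L^{(p^n)}$ is infinite, there are $b_1,\dots,b_l\in L^{(p^n)}$ such that $x\mapsto\sum b_ix_i$ is injective on $V$. The rational functions $1/(X+\sum b_ix_i)$, for $x\in V$, are linearly independent, and they have only finitely many $\F_p$-linear combinations. So we can choose $b_0\in L^{(p^n)}$ such that the elements
\[
\rho(x)=\frac1{b_0+\sum b_ix_i},\qquad x\in V,
\]
are defined and linearly independent over $\F_p$. If $W_0$ is the span of $\rho(S)$, then $S=\{x\in V:\rho(x)\in W_0\}$. Now apply Proposition~\ref{key}(a) to $W_0,\dots,W_l$.
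\end{proof}

\begin{lemma}\label{frob}
There is a formula, depending only on $p$, whose instances include the graph of $y\mapsto y^Q$ on $L$ for every power $Q$ of $p$.
\end{lemma}

\begin{proof}
For $u,v\in L^2$ write $u\preceq v$ if there is an instance $S$ of $\phi_2$ that contains $v$ and in which every element other than $u$ has the form $s^{(p)}$ with $s\in S$. This relation is first-order.

Let $Q=p^i$ and $T=t^{pQ}$. Suppose that $(T,a)\preceq(T^Q,b)$. Since $t$ is not a $p$-th power in $L$, taking successive $p$-th roots of $(T^Q,b)$ must lead to $(T,a)$. Hence $b=a^Q$. Conversely, if $a\in L^{(pQ)}$, then $(T,a)\preceq(T^Q,a^Q)$, by Lemma~\ref{deep} applied to the $i+1$ pairs $(T^{p^j},a^{p^j})$ with $0\leq j\leq i$. We claim that
\[
z=y^Q\iff\forall a,b\ \big((T,a)\preceq(T^Q,b)\rightarrow bz-ay\in\wp(L)\big).
\]
The implication from left to right follows from $b=a^Q$. If the right side holds, then $a^Q(z-y^Q)\in\wp(L)$ for all $a\in L^{(pQ)}$. Proposition~\ref{key}(b), applied to the power $pQ^2$, gives $z=y^Q$. The displayed formula depends on $Q$ only through the parameters $T$ and $T^Q$.
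\end{proof}

Let $S\subseteq L^l$ be any finite set, and let $Q=p^{|S|}$. Then $\{x^{(Q)}:x\in S\}$ is an instance of $\phi_l$, and Lemma~\ref{frob} recovers $S$ from it. This proves the first assertion of Theorem~\ref{finite}. We call the instances of the resulting formulas {\em coded} sets. We may quantify over them. Every finite set is coded, though some coded sets may be infinite.

\subsection{Constructing a model with addition and multiplication}

\begin{proposition}\label{arith}
There is $\xi\in L\setminus k$ such that the set $\calN_\xi=\{\xi^{p^i}:i\geq0\}$ is definable, together with the addition and multiplication of the indices $i$. The formulas depend only on $p$, and $\xi$ is their only parameter.
\end{proposition}

\begin{proof}
Take $E$ as in Proposition~\ref{key}(b). As $1\notin Z(E,L_0)$, some $\xi\in E$ is not in $\wp(L_0)$. Since $k=\wp(k)$, the coset $\xi+\wp(L)$ does not meet $k$.

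An element $x\in L\setminus k$ has only finitely many iterated $p$-th roots in $L$, because by separability they all lie in the function field $K_0(x)$. Hence $x\in\calN_\xi$ if and only if $x-\xi\in\wp(L)$ and $x$ belongs to a coded set $S$ in which every element other than $\xi$ is the $p$-th power of an element of $S$.

Write $[i]=\xi^{p^i}$, so that $[0]=\xi$ and $[i+1]=[i]^p$. Then $i+j=l$ if and only if $([i],[j],[l])$ belongs to a coded set $S\subseteq\calN_\xi^3$ each of whose elements has the form
\[
([a],[0],[a]),\qquad\text{or}\qquad([a],[b+1],[c+1])\ \text{ with }([a],[b],[c])\in S.
\]
Indeed, if $i+j=l$ there is a finite such set, and the converse follows by induction on $j$. Multiplication is defined in the same way, using $([a],[0],[0])$ and $([a],[b+1],[c+a])$.
\end{proof}

We can now finish the proof of Theorem~\ref{finite}. Call a set $S\subseteq\calN_\xi\times L$ a {\em computation} from $x_1,\dots,x_l$ if for each $([i],y)\in S$, either $y\in\{1,x_1,\dots,x_l\}$, or $y$ is obtained by one field operation from the second entries of pairs in $S$ with index less than $i$. By induction on $i$, all second entries of a computation lie in $\F_p(x_1,\dots,x_l)$. Every element of this field occurs in a finite computation. So $\F_p(x_1,\dots,x_l)$ is the set of second entries of coded computations, and it is definable.

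\section{Artin--Schreier equations over abelian extensions of degree prime to $p$}\label{tame}

\begin{notation}\label{not:M}
Let $M$ be a finite separable extension of $k(t)$, and let $\tM$ be the compositum of its abelian extensions of degree prime to $p$. We write $x'=dx/dt$. The kernel of this derivation on $\tM$ is $\tM^{(p)}$.

By Kummer theory, $\tM=\bigoplus_\chi M_\chi$, where $\chi$ runs over the continuous characters $\Gal(\tM/M)\to k^\times$ and each eigenspace $M_\chi$ has dimension one over $M$. Let $x_\chi$ be the component of $x$ in $M_\chi$. The map $\chi\mapsto\chi^p$ is bijective, and
\[
(x^p)_{\chi^p}=(x_\chi)^p,\qquad (x')_\chi=(x_\chi)'.
\]
Once $\chi$ is fixed, we write $M_s$ for $M_{\chi^{p^s}}$ and $x_s$ for $x_{\chi^{p^s}}$, where $s\in\Z$. These are periodic in $s$.

The height of a nonzero vector $x$ over $M$ is $h(x)=-\sum_\pp\min_i\ord_\pp x_i$, where $\pp$ runs over the primes of $M/k$. It is invariant under scaling, so it is also defined for nonzero vectors with entries in one eigenspace. We have $h(x^{(p)})=p\,h(x)$, and a fixed $M$-linear map raises heights by at most a constant.

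The height of a single element $a\in M$ means the height of $(1,a)$. If $a\neq0$, it bounds $|\ord_\pp a|$ for every $\pp$. If the pole divisor of $a$ is at most $\DD$, then that of $a'$ is at most $2\DD$ plus the zero divisor of $dt$. So field operations and differentiation take elements of bounded height to elements of bounded height.
\end{notation}

\begin{definition}\label{nondeg}
For $a\in M^m$ define vectors $a_{[i]},a_{[i,j]}\in M^m$, for $0\leq i,j<p$, by the unique expansions
\[
a=\sum_i t^ia_{[i]}^{(p)},\qquad a_{[i]}=\sum_j t^ja_{[i,j]}^{(p)}.
\]
We call $a$ {\em nondegenerate} if the $m/2$ vectors $a,a_{[i]},a_{[i,j]}$ and their $m/2$ derivatives together form a basis of $M^m$.
\end{definition}

By Lemma~\ref{exist} in the appendix, $(1,t,\dots,t^{m-1})$ is an example. In the notation $Z(a,\tM)$ we identify a vector $a$ with its set of entries.

\begin{lemma}\label{height}
Let $a\in M^m$ be nondegenerate. There is a constant $C$ with the following property. If $z\in Z(a,\tM)$ and $\chi$ is a character for which the $z_s$ are not all zero, then there is a periodic sequence of nonzero elements $\gamma_s\in M_s$ such that $\gamma_{s-1}^p/\gamma_s$ and $z_s/\gamma_s$ have height at most $C$ for all $s$.
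\end{lemma}

\begin{proof}
All implied constants will be independent of $z$, $\chi$ and $s$. Choose $y\in\tM^m$ with $y^{(p)}-y=za$. Its components $y_s\in M_s^m$ satisfy
\begin{equation}\label{rec}
y_{s-1}^{(p)}=y_s+z_sa .
\end{equation}
Let $T_1$ be the span of $a$ and the $a_{[i]}$, and denote these $p+1$ vectors by $v_0,\dots,v_p$. Let $T_2$ be the span of $T_1$ and the $a_{[i,j]}$, and let $U$ be the span of the $v_i$ and the $v_i'$. We use the same letters for the spans over $M$ and over $\tM$. By nondegeneracy, a vector in $T_2$ with derivative zero is zero. In particular,
\begin{equation}\label{nopower}
x^{(p)}\in T_2\ \Longrightarrow\ x=0 .
\end{equation}

We first show that $y_s\notin U$ for every $s$. The space $U$ is contained in the span of the vectors $a_{[i]}^{(p)}$ and $a_{[i,j]}^{(p)}$. If $y_s\in U$, then $y_{s-1}^{(p)}$ lies in this span by (\ref{rec}). Raising the entries of a matrix to the $p$-th power preserves its rank, so $y_{s-1}$ lies in the span of the $a_{[i]}$ and $a_{[i,j]}$. Then $y_{s-2}^{(p)}\in T_2$, so $y_{s-2}=0$. By (\ref{rec}) and (\ref{nopower}) all earlier terms vanish too. By periodicity all the $y_s$ vanish, and hence so do all the $z_s$, contrary to hypothesis.

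Put $H=\max_sh(y_s)$. Fix the matrix $\Pi$ of a projection of $M^m$ with kernel $T_1$. Then $\Pi y_s\neq0$, and $\Pi^{(p)}a=\sum_it^i(\Pi a_{[i]})^{(p)}=0$. So (\ref{rec}) gives $(\Pi y_s)^{(p)}=\Pi^{(p)}y_{s+1}$, and therefore
\begin{equation}\label{first}
p\,h(\Pi y_s)\leq H+O(1).
\end{equation}

Next we recover $y_{s-1}$, up to scaling, from $\Pi y_s$. Let $\gamma$ be a nonzero entry of $\Pi y_s$, and put $x=\Pi y_s/\gamma$ and $Y=y_{s-1}^{(p)}/\gamma$. These vectors lie in $M^m$, and $x\notin U$. We have $Y=x+\sum\beta_iv_i$ for some $\beta_i\in M$, and $Y'=\lambda Y$ with $\lambda=-\gamma'/\gamma$. Hence
\[
x'+\sum\beta_iv_i'\equiv\lambda x\pmod{T_1}.
\]
Fix linear forms $\ell_i$ that vanish on $T_1$ and satisfy $\ell_i(v_j')=\delta_{ij}$. From a fixed basis of the forms vanishing on $U$, choose $\ell$ with $\ell(x)\neq0$. Applying these forms to the congruence gives $\lambda=\ell(x')/\ell(x)$ and $\beta_i=\lambda\ell_i(x)-\ell_i(x')$. Thus
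\[
\ell(x)Y=\ell(x)x+\sum_i\big(\ell(x')\ell_i(x)-\ell(x)\ell_i(x')\big)v_i .
\]
One entry of $x$ is $1$, so the poles of its entries are bounded by an effective divisor $\DD$ of degree $h(x)$. The poles on the right side are bounded by $3\DD$ plus a fixed divisor. Consequently
\begin{equation}\label{second}
p\,h(y_{s-1})=h(Y)\leq3\,h(\Pi y_s)+O(1).
\end{equation}
Combining (\ref{first}) and (\ref{second}) we get $p^2H\leq3H+O(1)$. As $p^2>3$, it follows that $H=O(1)$.

Finally let $\gamma_s$ be the first nonzero entry of $y_s$. The entries of $y_s/\gamma_s$ have bounded height, and
\[
\frac{\gamma_{s-1}^p}{\gamma_s}\Big(\frac{y_{s-1}}{\gamma_{s-1}}\Big)^{(p)}-\frac{z_s}{\gamma_s}\,a=\frac{y_s}{\gamma_s}.
\]
The two vectors on the left are independent by (\ref{nopower}). Cramer's rule now bounds the heights of their coefficients.
\end{proof}

\begin{proposition}\label{kill}
Let $a\in M^m$ be nondegenerate, let $N(X)=\sum_jb_jX^{p^j}\in M[X]$, and let $Q\geq1$ be a power of $p$. There is $g\in\F_p[t]$ such that
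\[
z\in Z(a,\tM)\ \text{ and }\ g^QN(z)\in\wp(\tM)\quad\Longrightarrow\quad N(z)=0 .
\]
\end{proposition}

\begin{proof}
We take $g=t^{3\mu}+t^{2\mu+1}$, where $\mu$ is a large multiple of $p$. Implied constants will be independent of $\mu$, $z$ and $\chi$. Extend the degree function of $k(t)$ to a function $\deg$ on $\tM$ such that $-\deg$ is a valuation.

Suppose that $z$ satisfies the hypotheses and $N(z)\neq0$. Write $N(z)=w^{p^i}$ with $w\in\tM$, $p^i\leq Q$, and $i$ as large as possible. Put $R=Q/p^i$. Then $g^Rw\in\wp(\tM)$, and $w'\neq0$ if $R>1$.

Let $\chi$ be any character with $w_\chi\neq0$. Since
\[
w_\chi^{p^i}=\sum_jb_jz_{i-j}^{p^j},
\]
Lemma~\ref{height} applies to $z$ and $\chi$. The quotients $\gamma_{s-j}^{p^j}/\gamma_s$ have bounded height for bounded $j\geq0$. Dividing the last equation by $\gamma_{-1}^{p^{i+1}}$ therefore shows that $w_\chi/\gamma_{-1}^p\in M$ has bounded height. So does its logarithmic derivative, which is $\lambda_\chi=w_\chi'/w_\chi$. Moreover $p\deg\gamma_{s-1}-\deg\gamma_s=O(1)$. Taking the maximum of $|\deg\gamma_s|$ over a period gives $\deg\gamma_s=O(1)$. Hence $\deg w_\chi=O(1)$.

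Write $\eta^p-\eta=g^Rw$ with $\eta\in\tM$. For every $\chi$ we have
\begin{equation}\label{eta}
(\eta_{\chi^{1/p}})^p-\eta_\chi=g^Rw_\chi .
\end{equation}
If $B=\max_\chi\deg\eta_\chi$, then $pB\leq\max(B,\,3\mu R+O(1))$, so $B\leq3\mu R/p+O(1)$. We also have $\deg\eta_\chi'\leq\deg\eta_\chi+O(1)$. Indeed, a power of $\eta_\chi$ with exponent prime to $p$ lies in $M$, and logarithmic differentials of $M$ have at most simple poles. Differentiating (\ref{eta}) now gives
\begin{equation}\label{upper}
\deg\,(g^Rw_\chi)'\leq\frac{3\mu R}{p}+O(1).
\end{equation}

If $R>1$, choose $\chi$ with $w_\chi'\neq0$. Then $(g^Rw_\chi)'=g^Rw_\chi\lambda_\chi$ has degree $3\mu R+O(1)$. If $R=1$, choose $\chi$ with $w_\chi\neq0$. Then
\[
(gw_\chi)'=w_\chi\big(t^{3\mu}\lambda_\chi+t^{2\mu}(1+t\lambda_\chi)\big).
\]
For large $\mu$ this has degree $3\mu+O(1)$ if $\lambda_\chi\neq0$, and $2\mu+O(1)$ if $\lambda_\chi=0$. Since $3/p<2$, each case contradicts (\ref{upper}) when $\mu$ is large.
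\end{proof}

\section{Defining finite additive groups over arbitrary abelian extensions}\label{wild}

Two facts about Galois modules allow us to pass from $\tM$ to any abelian extension.

\begin{lemma}\label{fixed}
Let $M$ be as in Notation~\ref{not:M}, let $E\subseteq M$ be finite with $Z(E,\tM)=0$, and let $\Omega/M$ be abelian with group $G$. Then every nonzero quotient of the $G$-module $Z(E,\Omega)$ has a nonzero element fixed by $G$.
\end{lemma}

\begin{proof}
Write $G=G_p\times\Delta$, where $G_p$ is pro-$p$ and $\Delta$ has order prime to $p$. A pro-$p$ group has a nonzero fixed vector in every nonzero discrete $\F_p$-representation. So it suffices to show that $\Delta$ acts trivially on
\[
V=\{(z,(y_e)_{e\in E})\in\Omega\times\Omega^E:\ \wp(y_e)=ez\text{ for all }e\in E\},
\]
which maps onto $Z(E,\Omega)$. Averaging over $\Delta$ is a $G$-equivariant projection $V\to V^\Delta$. If its kernel were nonzero, it would contain a nonzero vector fixed by $G_p$. The entries of this vector lie in $\tM$, so $z=0$ and all $y_e\in\F_p$. But then the vector is fixed by $\Delta$, a contradiction.
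\end{proof}

\begin{lemma}\label{commute}
Let $\Omega/\Lambda$ be an abelian extension of fields of characteristic $p$, let $M$ be an intermediate field, and let $b\in M\cap\wp(\Omega)$. Then $\sigma b-b\in\wp(M)$ for all $\sigma\in\Gal(\Omega/\Lambda)$.
\end{lemma}

\begin{proof}
Write $b=\wp(y)$. For $\tau\in\Gal(\Omega/M)$ we have $\tau y-y\in\F_p$. Hence $(\tau-1)(\sigma-1)y=(\sigma-1)(\tau-1)y=0$, and $\sigma y-y\in M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
In (a) we may decrease $n$ and assume that $\dim W=n$. For (b) let $W$ be any $n$-dimensional subspace of $L^{(Q)}$. After enlarging $K$ inside $L$, we have $W\subseteq K^{(Q)}$.

Lemma~\ref{adjoint} in the appendix provides additive polynomials $N,P\in K[X]$ and elements $c_1,\dots,c_n\in K^{(Q)}$. The set of roots of $N$ is $W$, the coefficient of $X$ in $P$ is $1$, and for every field $\Lambda\supseteq K$,
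\begin{equation}\label{dual}
Z(\{c_1,\dots,c_n\},\Lambda)=N(\Lambda),\qquad zP(f)-f^QN(z)\in\wp(\Lambda)\quad(z,f\in\Lambda).
\end{equation}

Let $M$ be any finite separable extension of $K_0$. By Lemma~\ref{exist} there are $f_1,\dots,f_m\in\F_p(t)$ such that $a=(P(f_1),\dots,P(f_m))$ is nondegenerate. Let $f_{m+1}$ be the element $g$ given by Proposition~\ref{kill} for $M$, $a$, $N$ and $Q$. Put $r=n+m+1$, and define $e_1,\dots,e_r\in K$ and $E_M$ by
\[
(e_1^Q,\dots,e_r^Q)=(c_1,\dots,c_n,f_1^Q,\dots,f_{m+1}^Q),\qquad E_M=\{e_1^Q,\dots,e_r^Q\}.
\]
If $u\in Z(E_M,\tM)$, then by (\ref{dual}) we have $u=N(z)$ with $z\in Z(a,\tM)$, and $g^QN(z)\in\wp(\tM)$. So Proposition~\ref{kill} gives
\begin{equation}\label{vanish}
Z(E_M,\tM)=0 .
\end{equation}
Note that $r$ does not depend on $M$. We will now choose $M$, and an element $e_*\in L$, such that $E=E_M\cup\{e_*^Q\}$ satisfies $Z(E,L_0)=0$. Let $G=\Gal(L_0/K_0)$.

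\smallskip
{\em Case 1: there are only finitely many continuous homomorphisms $G\to\F_p$.} Let $M$ be the compositum of the extensions of $K_0$ of degree at most $p$ inside $L_0$. It is finite over $K_0$. Put $e_*=0$. Suppose that $Z(E,L_0)\neq0$. Since $\widetilde{K_0}\subseteq\tM$, Lemma~\ref{fixed} applies to $L_0/K_0$ and gives a nonzero $u\in K_0\cap Z(E,L_0)$. For $e\in E$, the roots of $y^p-y=eu$ lie in $L_0$ and have degree at most $p$ over $K_0$. So they lie in $M$, which contradicts (\ref{vanish}).

\smallskip
{\em Case 2: there are infinitely many.} Choose continuous homomorphisms $\psi_1,\dots,\psi_r\colon G\to\F_p$ and elements $\sigma_1,\dots,\sigma_r\in G$ with $\psi_j(\sigma_i)=\delta_{ij}$. Restriction identifies $G$ with $\Gal(L/L\cap K_0)$. By the additive form of Hilbert's Theorem 90 there are $\theta_j\in L$ with $\sigma\theta_j=\theta_j+\psi_j(\sigma)$ for all $\sigma\in G$. Let $M=K_0(\theta_1,\dots,\theta_r)$, choose $e_1,\dots,e_r$ for this $M$, and put
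\[
e_*=\theta_1e_1+\dots+\theta_re_r\in L\cap M .
\]
Then $\sigma_j(e_*^Q)-e_*^Q=e_j^Q$ for all $j$.

Suppose that $Z(E,L_0)\neq0$. Lemma~\ref{fixed}, applied to $L_0/M$, gives a nonzero $u\in M\cap Z(E,L_0)$. Apply Lemma~\ref{commute} to the elements $e_j^Qu$. As $e_j\in K$, we find that $\sigma u-u\in Z(E_M,M)$ for all $\sigma\in G$. By (\ref{vanish}), $u$ is fixed by $G$. Now apply Lemma~\ref{commute} to $e_*^Qu$. It gives
\[
e_j^Qu=\sigma_j(e_*^Qu)-e_*^Qu\in\wp(M)\qquad(1\leq j\leq r).
\]
Thus $u\in Z(E_M,M)$, which again contradicts (\ref{vanish}).

\smallskip
This proves (b). For (a), let $A=\{P(f_1),\dots,P(f_{m+1}),P(e_*)\}$. By (\ref{dual}), an element $z\in L$ lies in $Z(A,L)$ if and only if $N(z)\in Z(E,L)$. The latter group is zero, so $Z(A,L)=W$.
\end{proof}

\section{Defining a function field in its maximal abelian extension}\label{ground}

In this section we prove Theorem~\ref{dioph}.

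\begin{notation}
Let $\Omega=K_0^{\ab}$ and $G=\Gal(\Omega/K_0)$. For an integer $r\geq2$ put
\[
B=\{t^i:|i|\leq r\},\qquad A=\{t^i:|i|\leq r+2p\}.
\]
Apply Proposition~\ref{kill} with $a=(1,t,\dots,t^{m-1})$, $N=X$ and $Q=1$. It shows that $Z(B,\widetilde{K_0})=0$ for all large $r$, and we consider only such $r$.

For $x\in K_0$ and $\sigma\in G$ put $\langle x,\sigma\rangle=\sigma y-y\in\F_p$, where $\wp(y)=x$. By Artin--Schreier theory, $x\in\wp(K_0)$ if and only if $\langle x,\sigma\rangle=0$ for all $\sigma$, and every $\F_p$-linear form on $K_0/\wp(K_0)$ equals $\langle\,\cdot\,,\sigma\rangle$ for some $\sigma$.
\end{notation}

\begin{proposition}\label{geometric}
If $r$ is large enough, then $Z(A,\Omega)=K_0$.
\end{proposition}

\begin{proof}
Clearly $K_0\subseteq Z(A,\Omega)$. Suppose that the inclusion is strict. By Lemma~\ref{fixed} there is $z\in Z(A,\Omega)\setminus K_0$ such that $\delta(\sigma)=\sigma z-z$ lies in $K_0$ for all $\sigma\in G$. Then $D=\delta(G)$ is a nonzero finite subgroup of $K_0$. If $a\in A$ and $az=\wp(y)$, then $\langle a\delta(\sigma),\tau\rangle=(\tau-1)(\sigma-1)y$. Since $G$ is abelian,
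\begin{equation}\label{sym}
\langle a\delta(\sigma),\tau\rangle=\langle a\delta(\tau),\sigma\rangle\qquad(a\in A,\ \sigma,\tau\in G).
\end{equation}
We use this symmetry to bound the poles of the elements of $BD=\{bx:b\in B,\ x\in D\}$ independently of $r$.

Let $\pp$ be a prime of $K_0$ at which some element of $BD$ has a pole, and let $\nu\geq1$ be the largest order of such a pole. Put $V=\{x\in K_0:\ord_\pp x\geq-\nu\}$. Choose $e\in\{t^p,t^{-p}\}$ integral at $\pp$, taking $e=t^p$ when possible. A bar will denote the residue at $\pp$.

\smallskip
{\em Claim. Let $c\colon V\to k$ be additive and vanish on $V\cap\wp(K_0)$. Suppose that for some $\alpha,\beta\in k$ we have $c(e^2x)+\alpha c(ex)+\beta c(x)=0$ for all $x\in BD$. Then $c$ vanishes on $BD$.}

\smallskip
For each additive map $\varphi\colon k\to\F_p$ choose $\sigma_\varphi\in G$ with $\langle x,\sigma_\varphi\rangle=\varphi(c(x))$ for all $x\in V$. Write $\varphi\alpha$ for the map $s\mapsto\varphi(\alpha s)$, and put
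\[
w=e^2\delta(\sigma_\varphi)+e\,\delta(\sigma_{\varphi\alpha})+\delta(\sigma_{\varphi\beta}).
\]
Let $b\in B$, $\tau\in G$ and $x=b\delta(\tau)$. Since $b,be,be^2\in A$, equation (\ref{sym}) gives
\[
\langle bw,\tau\rangle=\varphi\big(c(e^2x)+\alpha c(ex)+\beta c(x)\big)=0 .
\]
Hence $w\in Z(B,K_0)=0$. If the finitely many elements $\delta(\sigma_\varphi)$ were not all zero, we could choose one of least order at a fixed pole of $e$. For this $\varphi$ the first term of $w$ would have smaller order than the other two, which is impossible. So $\delta(\sigma_\varphi)=0$ for all $\varphi$. Using (\ref{sym}) again, we get $\varphi(c(b\delta(\tau)))=\langle b\delta(\sigma_\varphi),\tau\rangle=0$ for all $\varphi$. This proves the claim.

\smallskip
Put $\kappa_\pp=|\ord_\pp t|+|\ord_\pp(dt/t)|$. Choose a uniformizer $\pi$ at $\pp$, taking $\pi=t-\bar t$ if $\kappa_\pp=0$, and write Laurent expansions as $x=\sum_ix_i\pi^{-i}$. Let $j$ be the largest positive integer prime to $p$ such that $x_j\neq0$ for some $x\in BD$. If there is none, let $j=0$.

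Suppose that $pj>\nu$. Then $c(x)=x_j$ vanishes on $V\cap\wp(K_0)$, because $\wp(y)\in V$ forces $\ord_\pp y\geq-\nu/p>-j$. Since $e\in k[[\pi^p]]$ and $j$ is maximal, $c(e^ix)=\bar e^{\,i}c(x)$ for $x\in BD$ and $i=1,2$. This contradicts the claim. Hence $pj\leq\nu$.

For $x\in BD$, the differential $dx$ has a pole of order at most $j+1$ at $\pp$, and no pole if $j=0$. Choose $x\in BD$ with a pole of order $\nu$, and $\epsilon=\pm1$ with $t^\epsilon x\in BD$. From
\begin{equation}\label{diff}
\epsilon x\,\frac{dt}t=t^{-\epsilon}d(t^\epsilon x)-dx
\end{equation}
we obtain $\nu\leq j+1+\kappa_\pp$. Together with $pj\leq\nu$, this gives $\nu\leq2+2\kappa_\pp$.

Next we show that $\kappa_\pp\neq0$. Suppose that $\kappa_\pp=0$. Then $j\geq1$ by (\ref{diff}), and $pj\leq\nu\leq j+1$. This forces $p=2$, $j=1$ and $\nu=2$. The additive map $c(x)=x_1+x_2^{1/2}$ vanishes on $V\cap\wp(K_0)$. Since $e=t^2\equiv\bar e\pmod{\pi^2}$, we have
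\[
c(e^ix)=\bar e^{\,i}x_1+\bar e^{\,i/2}x_2^{1/2}\qquad(x\in V,\ i\geq0).
\]
So the claim applies with $X^2+\alpha X+\beta=(X-\bar e)(X-\bar e^{1/2})$, and $c$ vanishes on $BD$. As $t$ is a unit at $\pp$, some $x\in D$ has a double pole. From $c(x)=0$ we get $x_2=x_1^2\neq0$. Then
\[
0=c(t^2x)=(\bar t^{\,2}+\bar t\,)x_1,\qquad 0=c(tx)=x_1^2+(\bar t+\bar t^{\,1/2})x_1 .
\]
The first equation gives $\bar t\in\F_2$, and the second then gives $x_1=0$, a contradiction.

We have shown that the poles of all elements of $BD$ are bounded by the divisor $\DD=\sum_{\kappa_\pp>0}(2+2\kappa_\pp)\pp$, which does not depend on $r$. But $t^r$ is a quotient of two nonzero elements of $BD$, so its height is at most $\deg\DD$. This is false for large $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dioph}]
Take $r$ as in Proposition~\ref{geometric}. We have $K\subseteq Z(A,K^{\ab})$. Conversely, let $z\in Z(A,K^{\ab})$. Since $K^{\ab}\subseteq\Omega$, we have $z\in K_0$. By Lemma~\ref{commute}, for every $\sigma\in\Gal(K^{\ab}/K)$,
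\[
\sigma z-z\in Z(A,K(z))\subseteq Z(B,K_0)=0 .
\]
Hence $Z(A,K^{\ab})=K$. Multiplying $A$ by $t^{r+2p}$ does not change this equality, and gives the theorem with $2r+4p$ in place of $r$.
\end{proof}

\begin{remark}\label{ideal}
For any abelian extension $L/K$, the equations of Theorem~\ref{dioph} define in $L$ a subset of $K$. Suppose that $\wp(L)$ contains a nonzero ideal of a ring $R$, where $t\in R$ and $R$ has fraction field $K$. Then this subset contains the ideal, so its quotients make up $K$. Thus $K$ is diophantine in $L$, and Corollary~\ref{h10} holds for $L$. An example is the maximal abelian extension of $K$ unramified outside the poles of $t$, with $R$ the integral closure of $F[t]$ in $K$.
\end{remark}

\section{Ring language}\label{coeff}

The model in Proposition~\ref{arith} uses the parameter $\xi$. Undecidability without parameters would follow from R.~Robinson's finitely axiomatized arithmetic, as in \cite[Section 5]{ES09}. Because all finite sets are coded, we can go further and recognize the parameters that give the standard model.

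\begin{proof}[Proof of Theorem~\ref{main}]
Substitute an arbitrary $\zeta\in L$ for $\xi$ in the formulas of Proposition~\ref{arith}. Call $\zeta$ {\em admissible} if they define a structure $\calN_\zeta$ satisfying the finitely many axioms for the nonnegative part of a discretely ordered ring. This is a first-order condition on $\zeta$. Call an admissible $\zeta$ {\em standard} if $\calN_\zeta$ is isomorphic to $\Z_{\geq0}$, that is, if all its bounded initial segments are finite. The element $\xi$ is standard.

An admissible $\zeta$ is standard if and only if, for every admissible $\omega$, every initial segment $\{y:y<x\}$ of $\calN_\zeta$ has an injection with coded graph into a bounded initial segment of $\calN_\omega$. This condition is necessary because finite sets are coded. It is sufficient because we can take $\omega=\xi$. So the set of standard elements is definable without parameters.

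Consider the pairs $(\zeta,x)$ with $\zeta$ standard and $x\in\calN_\zeta$. Call two pairs equivalent if there is a coded bijection between the corresponding segments $\{y:y<x\}$. The equivalence classes correspond to the nonnegative integers, and their sums and products can be computed in any standard $\calN_\zeta$. This is an interpretation of $\langle\Z_{\geq0},+,\cdot\rangle$ without parameters, and its formulas depend only on $p$.
\end{proof}

In particular, the first-order theory of $\Z$ is many-one reducible to that of $L$. So the second question in \cite[Section 6]{ES09} has a positive answer for all these fields.

\section{Open questions}

Our model of arithmetic uses universal quantifiers, and Remark~\ref{ideal} needs $L$ to contain many Artin--Schreier extensions of $K$. Neither argument settles the following.

\begin{question}
Is Hilbert's Tenth Problem undecidable for every abelian extension of a global function field?
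\end{question}

Commutativity enters twice, in the eigenspace decomposition of Section~\ref{tame} and in Lemma~\ref{commute}.

\begin{question}
Does Theorem~\ref{main} hold for Galois extensions with nilpotent or metabelian Galois group?
\end{question}

\section{Appendix}\label{appendix}

The first lemma supplies nondegenerate vectors, and the second records what we need about adjoint polynomials.

\begin{lemma}\label{exist}
Let $M$ be as in Notation~\ref{not:M}. The vector $(1,t,\dots,t^{m-1})$ is nondegenerate. If $P\in M[X]$ is additive and its coefficient of $X$ is $1$, then $(P(f_1),\dots,P(f_m))$ is nondegenerate for some $f_1,\dots,f_m\in\F_p(t)$.
\end{lemma}

\begin{proof}
Regard a vector in $M^m$ as a linear form on the polynomials in $M[X]$ of degree less than $m$, by listing its values on $1,X,\dots,X^{m-1}$. For $a=(1,t,\dots,t^{m-1})$ and such a polynomial $f$,
\[
f(t)=a(f),\qquad f(t^{1/p})=\sum_it^{i/p}a_{[i]}(f),\qquad f(t^{1/p^2})=\sum_{i,j}t^{(i+pj)/p^2}a_{[i,j]}(f).
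\]
So the common kernel of the $m/2$ forms $a,a_{[i]},a_{[i,j]}$ consists of the multiples of
\[
\Phi=(X-t)(X^p-t)(X^{p^2}-t).
\]
As $\deg\Phi=m/2$, these forms are a basis of the space $T$ of forms that vanish on the multiples of $\Phi$. It remains to show that $v\in T$ and $v'\in T$ imply $v=0$. Let $\Phi_t=\partial\Phi/\partial t$. For $0\leq i<m/2$, differentiating $v(\Phi X^i)=0$ gives $v(\Phi_tX^i)=0$. The three factors of $\Phi$ are distinct and irreducible, and each has $t$-derivative $-1$. So $\Phi_t$ is prime to $\Phi$, and the polynomials $\Phi_tX^i$ span $M[X]/(\Phi)$. Hence $v=0$.

For the second assertion, give $M$ the topology defined by a pole of $t$. The derivation is continuous. So are the maps $x\mapsto x_i$ defined by $x=\sum_{i<p}t^ix_i^p$, since the $x_i^p$ are fixed linear combinations of $x$ and its first $p-1$ derivatives. Nondegeneracy is the nonvanishing of a determinant, so it is an open condition. It is also preserved under multiplication by a nonzero $p^3$-th power, since this multiplies each of $a,a_{[i]},a_{[i,j]}$ by a nonzero element with derivative zero. Take $f_i=t^{\,i-1-p^3l}$. As $l\to\infty$, the element $t^{p^3l}P(f_i)$ tends to $t^{i-1}$. So any large $l$ will do.
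\end{proof}

\begin{lemma}\label{adjoint}
Let $Q=p^n$, and let $W\subseteq K^{(Q)}$ be an $\F_p$-subspace of dimension $n$. Put
\[
N(X)=\prod_{w\in W}(X-w)=\sum_{i=0}^nb_iX^{p^i},\qquad P(X)=\sum_{i=0}^nb_i^{1/p^i}X^{p^{n-i}}.
\]
Then $P\in K[X]$, its coefficient of $X$ is $1$, and there are $c_1,\dots,c_n\in K^{(Q)}$ such that \textup{(\ref{dual})} holds for every field $\Lambda\supseteq K$.
\end{lemma}

\begin{proof}
The polynomial $N$ is additive because $W$ is a finite additive group. We have $b_i\in K^{(Q)}$ and $b_n=1$, which gives the assertions about the coefficients of $P$. The $p^i$-th power of $zb_i^{1/p^i}f^{p^{n-i}}$ is $b_iz^{p^i}f^Q$. Summing over $i$ shows that $zP(f)-f^QN(z)\in\wp(\Lambda)$.

Let $w_1,\dots,w_n$ be a basis of $W$. Let $N_j$ be the additive polynomial of degree $p^{n-1}$ that vanishes on the span of the $w_i$ with $i\neq j$ and satisfies $N_j(w_j)=1$. Its coefficients lie in $K^{(Q)}$. The polynomial $\wp(N_j(X))$ has degree $Q$ and vanishes on $W$, so it equals $c_jN(X)$ with $c_j\in K^{(Q)}$. This shows that $N(\Lambda)\subseteq Z(\{c_1,\dots,c_n\},\Lambda)$.

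Conversely, let $u\in Z(\{c_1,\dots,c_n\},\Lambda)$, and let $z$ be a root of the separable polynomial $N(X)-u$. Then $\wp(N_j(z))=c_ju\in\wp(\Lambda)$, so $N_j(z)\in\Lambda$ for all $j$. Every conjugate of $z$ over $\Lambda$ therefore has the form $z+w$, where $w\in W$ and $N_j(w)=0$ for all $j$. Thus $w=0$, and $z\in\Lambda$.
\end{proof}

\begin{thebibliography}{KSW11}

\bibitem[AV96]{AV96}
D.~Abramovich and J.~F. Voloch, \emph{Lang's conjectures, fibered powers, and uniformity}, New York J. Math. \textbf{2} (1996), 20--34.

\bibitem[ES09]{ES09}
K.~Eisentr\"ager and A.~Shlapentokh, \emph{Undecidability in function fields of positive characteristic}, Int. Math. Res. Not. (2009); arXiv:0709.1739.

\bibitem[ES17]{ES17}
K.~Eisentr\"ager and A.~Shlapentokh, \emph{Hilbert's Tenth Problem over function fields of positive characteristic not containing the algebraic closure of a finite field}, J. Eur. Math. Soc. \textbf{19} (2017), 2103--2138.

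\bibitem[Feh26]{Feh26}
A.~Fehm, \emph{Existential definability in $\F_p(t)$}, arXiv:2612.11560.

\bibitem[KSW11]{KSW11}
I.~Kaplan, T.~Scanlon, and F.~O. Wagner, \emph{Artin--Schreier extensions in NIP and simple fields}, Israel J. Math. \textbf{185} (2011), 141--153.

\bibitem[MSU24]{MSU24}
C.~Martinez-Ranero, D.~Salcedo, and J.~Utreras, \emph{Undecidability of infinite algebraic extensions of $\F_p(t)$}, arXiv:2409.01492.

\bibitem[MU24]{MU24}
C.~Martinez-Ranero and J.~Utreras, \emph{Undecidability of infinite towers of Kummer extensions of $\F_p(t)$}, arXiv:2410.22947.

\bibitem[MRS26]{MRS26}
B.~Mazur, K.~Rubin, and A.~Shlapentokh, \emph{The first-order theory of the ring of integers of any abelian extension of $\mathbb Q$ is undecidable}, arXiv:2611.19103.

\bibitem[Oes84]{Oes84}
J.~Oesterl\'e, \emph{Nombres de Tamagawa et groupes unipotents en caract\'eristique $p$}, Invent. Math. \textbf{78} (1984), 13--88.

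\bibitem[Ore33]{Ore33}
O.~Ore, \emph{On a special class of polynomials}, Trans. Amer. Math. Soc. \textbf{35} (1933), 559--584.

\bibitem[PV26]{PV26}
H.~Pasten and X.~Vidaux, \emph{Diophantine sets over global function fields}, arXiv:2611.31218.

\bibitem[Phe91]{Phe91}
T.~Pheidas, \emph{Hilbert's tenth problem for fields of rational functions over finite fields}, Invent. Math. \textbf{103} (1991), 1--8.

\bibitem[Rob62]{Rob62}
J.~Robinson, \emph{On the decision problem for algebraic rings}, in: Studies in Mathematical Analysis and Related Topics, Stanford Univ. Press, 1962, 297--304.

\bibitem[Rum80]{Rum80}
R.~Rumely, \emph{Undecidability and definability for the theory of global fields}, Trans. Amer. Math. Soc. \textbf{262} (1980), 195--217.

\bibitem[SS24]{SS24}
A.~Shlapentokh and C.~Springer, \emph{First-order definitions of rings of integral functions over algebraic extensions of function fields and undecidability}, arXiv:2411.14960.

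\bibitem[Spr26]{Spr26}
C.~Springer, \emph{Definability and undecidability via the torsion subgroup of units}, arXiv:2609.27210.

\bibitem[Vid94]{Vid94}
C.~Videla, \emph{Hilbert's tenth problem for rational function fields in characteristic $2$}, Proc. Amer. Math. Soc. \textbf{120} (1994), 249--253.

\end{thebibliography}
\end{document}
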